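# Radiative expansion of a pair of corotating vortices for the Gross–Pitaevskii equation in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two vortices of degree one for the Gross–Pitaevskii equation in the plane, initially at a large distance $D$. The point vortex law makes them rotate forever at constant distance. Formal computations predict instead that they emit sound and that their distance obeys $\dot d=32\pi d^{-5}$. We prove that the vortices do separate, and we determine the exponent of the time scale. For all well prepared data and small $\lambda>0$, the distance first reaches $(1+\lambda)D$ at a time $T$ with
$$D^{6-\kappa}\le T\le(1+\kappa)\frac{\lambda D^6}{32\pi},$$
where $\kappa>0$ is arbitrarily small. In particular, no exact solution has the form of a widely separated, rigidly rotating pair. No symmetry or spectral hypothesis is made. The proof rests on a direct verification of the Fermi golden rule for the second harmonic of the rotation.

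## I. Introduction

We consider the equation
$$i\partial_t\psi+\Delta\psi+(1-|\psi|^2)\psi=0,\qquad x\in\mathbb R^2,\tag{1}$$
for fields of degree two at infinity. We identify $x$ with $z=re^{i\theta}$, write $\nabla^\perp=(-\partial_2,\partial_1)$, and put
$$\eta=|\psi|^2-1,\qquad j=j(\psi)=\operatorname{Im}(\bar\psi\nabla\psi),\qquad e(\psi)=\tfrac12|\nabla\psi|^2+\tfrac14\eta^2 .$$
The phase space $\mathcal X$ consists of the $\psi\in H^1_{loc}$ such that $e(e^{-2i\theta}\psi)$ is integrable on $\{r>1\}$. The Cauchy problem is globally solvable in $\mathcal X$, and it conserves the renormalized energy
$$\mathcal E(\psi)=\lim_{R\to\infty}\Big(\int_{r<R}e(\psi)-4\pi\log R\Big)$$
(see Appendix A).

Widely separated vortices of (1) move like the point vortices of an ideal fluid. This was derived formally by Neu [17]. It was proved by Colliander and Jerrard [6] and Lin and Xin [14] in bounded domains, and by Bethuel, Jerrard and Smets [4] in the plane. For two vortices of degree one at distance $d$, the law gives a uniform rotation with angular velocity $4/d^2$.

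Ovchinnikov and Sigal [18] found by a formal expansion that this motion cannot last. The pair radiates, its energy $-2\pi\log d$ decreases, and the distance should grow like $t^{1/6}$. In our units the predicted law is
$$\dot d=32\pi\,d^{-5}.\tag{2}$$
The analogous computation for a gas is due to Klyatskin [12].

The rigorous results known to us stop far short of the time scale of (2), which amounts to about $d^4$ turns. The theorems in [4, 6, 14] cover a bounded number of turns. The refined estimates of Jerrard and Spirn [11], in bounded domains, cover a logarithmic number. Del Pino, Juneman and Musso [7] recently justified the first radiative correction to the point vortex law, again for a bounded number of turns. Longer time scales are raised as a question in [9]. In a disc, where sound cannot escape, periodic solutions with rotating vortices do exist [20]. To our knowledge it has remained open whether a pair in the plane ever separates.

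Our starting point is the work of Adami, Noja and Ortoleva [1] on a Schrödinger equation with a nonlinearity concentrated at a point. There the second harmonic of a neutral mode falls in the continuous spectrum and drains the mode, by the mechanism known as the nonlinear Fermi golden rule (see [19]). Because the coupling takes place at one point, they compute its coefficient and do not have to assume that it is nonzero.

The same idea applies here. The pair is a neutral oscillation whose second harmonic has frequency $8/d^2$ and wavelength of order $d^2$. On that scale the pair is a point source, described by one complex number $q$, and its coupling to sound is explicit. In place of the normal forms and dispersive estimates of [1], we test the conservation laws against a free wave built from the signal $q(t)$ itself. This requires no decay of the solution, only a bound on its energy.

For $b=(b_1,b_2)\in\mathbb C^2$ set
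$$G_b=|(z-b_1)(z-b_2)|,\qquad u_b=\frac{(z-b_1)(z-b_2)}{G_b},\qquad A_b=j(u_b)=\nabla^\perp\log G_b .$$
We write $u_a$, $A_a$ when $b=(a,-a)$. Let $W(D)=2\gamma-2\pi\log D$, where $\gamma$ is the core energy recalled in Appendix B. We call $\psi\in\mathcal X$ a **$(D,\delta)$-pair** if, for some $a$ with $|a|=D/2$,
$$\mathcal E(\psi)\le W(D)+\delta,\qquad \int_{|x\pm a|>\delta D}e(\bar u_a\psi)\le\delta .\tag{3}$$
The integral is over the complement of both discs. The product of two standard vortices centred at $\pm a$ is such a pair for any $\delta>0$, once $D$ is large (see [4]).

Fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$. We measure the configuration through the quadrupole moment of its vorticity:
$$q(t)=\frac1{\pi D^2}\int\chi(x/D)\,z^2\operatorname{curl}j\,dx,\qquad d(t)=D\,|q(t)|^{1/2}.\tag{4}$$

**Theorem (Radiative expansion of a vortex pair).** *For every $\kappa\in(0,1)$ there is $\lambda_0>0$ with the following property. Let $0<\lambda\le\lambda_0$. Let $\psi_n$ be solutions of (1) such that $\psi_n(0)$ is a $(D_n,\delta_n)$-pair, with $D_n\to\infty$ and $\delta_n\to0$. Let $T_n$ be the first positive time at which $d_n(t)=(1+\lambda)D_n$. Then, for large $n$,*
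$$D_n^{6-\kappa}\le T_n\le(1+\kappa)\frac{\lambda D_n^6}{32\pi}.\tag{5}$$
*Moreover, $\psi_n(t)$ is a $(D_n,\kappa)$-pair for $0\le t\le T_n$. Uniformly on this interval, $d_n(t)\ge(1-o(1))D_n$, and for every $h\in C_c^\infty$*
$$\int h(x/D_n)\operatorname{curl}j(\psi_n(t))\,dx-2\pi\sum_\pm h\big(\pm\tfrac12\sqrt{q_n(t)}\big)\longrightarrow0.\tag{6}$$

**Corollary.** *There are $\delta_0,D_0>0$ such that, for $D\ge D_0$, no solution of (1) is a $(D,\delta_0)$-pair for all $t\in[0,D^6]$. In particular, no rigidly rotating solution is a $(D,\delta_0)$-pair.*

By (6), $d_n$ is the distance between the two vortices, up to $o(D_n)$. Since $\lambda$ is arbitrarily small, the lower bound in (5) says that this distance stays equal to $(1+o(1))D_n$ for $D_n^{4-\kappa}$ turns. The upper bound has the constant predicted by (2).

We do not prove (2) in full. The lower bound gives the exponent but not the constant, and we follow the pair only while its relative expansion is small. The asymptotics as $t\to\infty$ remain open.

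Several other ingredients are borrowed. Writing the flow as a wave equation forced by its stress is Lighthill's idea [13], and the expression of the source through a moment of the vorticity is Möhring's [15]. The separation of a smooth phase follows [8, 9]. The motion law on short intervals is proved as in [6], and Section IV uses a radial multiplier of Morawetz type [16].

## II. Modulation equations

### A. Decomposition away from the cores

Let $\mathbb T=2\operatorname{Re}(\nabla\psi\otimes\nabla\bar\psi)+\frac12\eta^2I$, so that $|\mathbb T|\le Ce(\psi)$. Solutions of (1) satisfy
$$\eta_t+2\operatorname{div}j=0,\qquad j_t+\operatorname{div}\mathbb T+\nabla\big(\eta-\tfrac12\Delta\eta\big)=0\tag{7}$$
in distributions. This follows by mollifying (1) in $x$, since $\eta\psi\in C(\mathbb R,L^2_{loc})$. In particular, for $h\in C_c^\infty$,
$$\frac d{dt}\int h\operatorname{curl}j=-\int\mathbb T:\nabla\nabla^\perp h.\tag{8}$$
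We use without comment that $|j|\le(1+|\eta|)|\nabla\psi|$, and that for unimodular $u,u'$
$$e(\bar u'\psi)\le2e(\bar u\psi)+(1+\eta)|j(u)-j(u')|^2 .$$

Fix a radial mollifier $\phi$ supported in the unit disc.

**Lemma II.1.** *Let $m^2=\int_{B_2(x_0)}e(v)$ be small enough, and put $v_1=\phi*v$. On $B_1(x_0)$ we have $||v_1|-1|\le Cm$. Write*
$$v_1=|v_1|e^{i\varphi},\qquad v=e^{i\varphi}(1+w),\qquad w=\alpha+i\beta,\qquad\Theta=\varphi+\beta .$$
*Then $j(v)=\nabla\Theta+p$ and, with the norms on the left taken on $B_1(x_0)$,*
$$\|\nabla\varphi\|_\infty+\|\nabla w\|_2\le C\|\nabla v\|_{L^2(B_2(x_0))},\qquad\|w\|_4\le Cm,\qquad\|p\|_1\le Cm^2.\tag{9}$$

*Proof.* Poincaré's inequality gives $\|v-v_1(x)\|_{L^2(B_1(x))}\le Cm$, and $||v|-1|\le|\eta|$. Hence $||v_1|-1|\le Cm$. Moreover $|\nabla v_1|\le C\|\nabla v\|_{L^2(B_2(x_0))}$. The estimates now follow from Sobolev's inequality and the formulas
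$$w=e^{-i\varphi}(v-v_1)+|v_1|-1,\qquad\nabla w=e^{-i\varphi}(\nabla v-iv\nabla\varphi),\qquad p=\eta\nabla\varphi+\operatorname{Im}(\bar w\nabla w).\qquad\square$$

From now on $\delta\le\delta_*$, where $\delta_*\le1/100$ is a small absolute constant, and $D$ is large depending on $\delta$. Constants $C$ depend on neither $D$ nor $\delta$. Note that a $(D,\delta)$-pair is a $(D,\delta')$-pair for every $\delta'\ge\delta$.

**Lemma II.2.** *Let $\psi$ be a $(D,\delta)$-pair. There is a function $\mathsf p\ge0$ with $\int_{r<D}\mathsf p\le C$ and $\int_{\ell<r<2\ell}\mathsf p\le C\sqrt\delta$ for $\ell\ge D$, such that*
$$\Big|\int h\operatorname{curl}j-2\pi h(a)-2\pi h(-a)\Big|\le\int|\nabla h|\,\mathsf p\tag{10}$$
*for every compactly supported Lipschitz $h$ that is constant on each disc $|x\pm a|\le2\delta D$. Furthermore,*
$$\int_{r<R}e(\psi)\le2\pi\log D+C\log(2R/D),\qquad R\ge D.\tag{11}$$

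*Proof.* Apply Lemma II.1 to $v=\bar u_a\psi$ outside the two discs. Since $\int|\nabla\varphi|^2\le C\delta$, the phase cannot wind in the annuli $D/8<|x\pm a|<D/4$, so it is single valued. Thus $j=A_a+\nabla\Theta+(p+\eta A_a)$. This gives (10), with $\mathsf p=|p+\eta A_a|$ outside the discs and $\mathsf p=0$ inside.

For any $b$ we have
$$e(\psi)=e(\bar u_b\psi)+A_b\cdot j-\tfrac12(1+\eta)|A_b|^2 .$$
Let $\Omega=\{L_1<G_b<L_2\}$, and let $h$ be $\log(G_b/L_2)$ truncated to the interval $[\log(L_1/L_2),0]$. Then $\nabla^\perp h=1_\Omega A_b$ and $\int_\Omega|A_b|^2=4\pi\log(L_2/L_1)$. Therefore
$$\int_\Omega e(\psi)=\int_\Omega e(\bar u_b\psi)+2\pi\log\frac{L_2}{L_1}-\big\langle\operatorname{curl}j-2\pi\delta_{b_1}-2\pi\delta_{b_2},h\big\rangle-\frac12\int_\Omega\eta|A_b|^2.\tag{12}$$
If $|b_i|\le3D/4$ and $L_1=4D^2$, the last two terms are $O(1/D)$, by (10) and (3). Letting $L_2\to\infty$, we obtain
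$$\int_{G_b<4D^2}e(\psi)+\int_{G_b>4D^2}e(\bar u_b\psi)=\mathcal E(\psi)+2\pi\log(4D^2)+O(1/D).\tag{13}$$
Together with (3), this proves (11). $\square$

**Lemma II.3.** *Let $\psi_n$ be $(D_n,\delta)$-pairs, with $D_n\to\infty$ and $a_n/D_n\to a$. Along a subsequence, there are points $b_1,b_2$ with $|b_1-a|\le2\delta$ and $|b_2+a|\le2\delta$ such that*
$$\int h(x/D_n)\operatorname{curl}j(\psi_n)\to2\pi\big(h(b_1)+h(b_2)\big),\tag{14}$$
*uniformly for $h$ in bounded sets of Lipschitz functions supported in a fixed disc. Moreover, for every $\rho>0$,*
$$\limsup\int_{|x-D_nb_i|>\rho D_n}e(\bar u_{D_nb}\psi_n)\le\limsup\big(\mathcal E(\psi_n)-W(D_n)\big)+2\pi\log|b_1-b_2|.\tag{15}$$

*Proof.* By (11) and Theorem VI.1(a), the rescaled vorticities converge along a subsequence to $2\pi\sum k_i\delta_{x_i}$, with integers $k_i$ and $\sum|k_i|\le2$. By (10), the limit is carried by the two closed discs of radius $2\delta$ about $\pm a$, and it gives mass $2\pi$ to each. This proves (14).

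Write $D=D_n$, and use (12) for the points $Db$, with $L_1=\rho D^2$ and $L_2=4D^2$. The last two terms tend to zero, by (14) and (11). Combining this with (13), we get
$$\int_{G_{Db}<\rho D^2}e(\psi_n)+\int_{G_{Db}>\rho D^2}e(\bar u_{Db}\psi_n)=\mathcal E(\psi_n)+2\pi\log(\rho D^2)+o(1).$$
For small $\rho$, the first domain contains two disjoint discs about the points $Db_i$, of radius $D\rho(1-C\rho)/|b_1-b_2|$. By Theorem VI.1(b), the first integral is at least
$$2\pi\log\frac{D\rho}{|b_1-b_2|}+2\gamma-C\rho-o(1).$$
The second integral increases as $\rho$ decreases, so (15) follows on letting $\rho\to0$. $\square$

### B. Equation for the centre

Let $P(t)=\int\chi(x/D)\,z\operatorname{curl}j$.

**Lemma II.4.** *If $\psi(t)$ is a $(D,\delta)$-pair for $0\le t\le T\le D^6$, then $|P(t)-P(0)|\le C\log D$ on $[0,T]$.*

*Proof.* By (10), replacing $\chi(x/D)$ with $\chi(x/D^7)$ changes $P$ by $O(\log D)$. The Hessian of $z\chi(x/D^7)$ is $O(D^{-7})$, and it is supported in an annulus where the energy is $O(1)$. By (8), the modified quantity has time derivative $O(D^{-7})$. $\square$

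### C. Equation for $q$

**Lemma II.5.** *Given $\nu,\Lambda>0$, there is $\delta>0$ such that the following holds for large $D$. If $\psi(t)$ is a $(D,\delta)$-pair on an interval, then for $t,t'$ in that interval with $|t-t'|\le\Lambda D^2$,*
$$\big||q(t)|-1\big|\le\nu,\qquad\big|q(t')-e^{8i(t'-t)/D^2}q(t)\big|\le\nu .$$

*Proof.* It suffices to consider sequences with $D\to\infty$ and $\delta\to0$. Rescale space by $D$ and time by $D^2$. Call the new time $s$, and call the rescaled points in (3) $\pm a(s)$, so that $|a|=1/2$. By Lemma II.3, the vorticity differs from $2\pi(\delta_a+\delta_{-a})$ by $o(1)$, uniformly in $s$. In particular $q=4a^2+o(1)$. By (3), $\mathbb T-2A_a\otimes A_a\to0$ in $L^1$ on compact sets at a fixed distance from $\pm a$.

If $h$ is affine near $a$ and near $-a$, then
$$-\int A_a\otimes A_a:\nabla\nabla^\perp h=2\pi\sum_\pm\nabla h(\pm a)\cdot(\nabla\theta)(\pm2a).$$
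To see this, replace the two point vortices by small radial blobs, which does not change the left side. For a smooth divergence free field $A$, that side equals $\int(A\cdot\nabla h)\operatorname{curl}A$, and the self-interaction of each blob vanishes by symmetry.

Fix $s_0$, and let $h=z\chi(8(z-a(s_0)))$ and $y=\frac1{2\pi}\int h\operatorname{curl}j$. As long as $|q(s)-q(s_0)|\le1/10$, we can choose the sign of $a(s)$ so that $|a(s)-a(s_0)|\le1/8$. Then $y=a+o(1)$, and (8) gives $\dot y=4iy+o(1)$. Hence
$$q(s)=e^{8i(s-s_0)}q(s_0)+o(1).$$
Since $q$ is continuous, this holds for $|s-s_0|\le1/100$. Finitely many repetitions prove the lemma. $\square$

### D. Persistence of the pair

**Proposition II.6.** *Given $\delta\le\delta_*$, let $\lambda>0$ be small enough. Let $\psi_n$ and $T_n$ be as in the Theorem, with $T_n=\infty$ allowed. For large $n$, $\psi_n(t)$ is a $(D_n,\delta)$-pair for $0\le t\le\min(T_n,D_n^6)$. For any sequence $t_n$ in these intervals, the points given by Lemma II.3 for $\psi_n(t_n)$ satisfy*
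$$b_2=-b_1,\qquad q_n(t_n)\to4b_1^2,\qquad1\le2|b_1|\le1+\lambda,$$
*and the left side of (15) is at most $2\pi\lambda$.*

*Proof.* At $t=0$, Lemma II.3 applies with arbitrarily small $\delta$. Hence $P_n(0)=o(D_n)$ and $|q_n(0)|\to1$.

Suppose that $\psi_n$ is a $(D_n,\delta)$-pair on $[0,t_n]$, where $t_n\le\min(T_n,D_n^6)$. Lemma II.4 gives $b_1+b_2=0$. Thus $q_n(t_n)\to4b_1^2$, and $2|b_1|\le1+\lambda$ by the definition of $T_n$. By conservation of $\mathcal E$, the right side of (15) is at most $2\pi\log(2|b_1|)\le2\pi\lambda$. The left side is nonnegative, so $2|b_1|\ge1$.

Now put $a=D_nb_1/(2|b_1|)$. Then $|a-D_nb_1|\le\lambda D_n/2$, and therefore
$$\limsup\int_{|x\pm a|>\delta D_n}e(\bar u_a\psi_n(t_n))\le4\pi\lambda+C\lambda^2\delta^{-2}<\delta$$
if $\lambda$ is small. The minimum over $a$ of the integral in (3) is continuous in time. Hence (3) cannot be lost before the time $\min(T_n,D_n^6)$. $\square$

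## III. Radiation of the second harmonic

In this section we bound from below the energy carried away from the pair. Set
$$F(t)=\inf_{|b_1|,|b_2|\le3D/4}\ \int_{r>D}e(\bar u_b\psi(t)).$$

**Proposition III.1.** *For every $\kappa\in(0,1)$ there is $\delta>0$ with the following property. Fix $\tau\in(0,1]$, and let $\psi(t)$ be a $(D,\delta)$-pair for $0\le t\le T=\tau D^6$. Then, as $D\to\infty$,*
$$8\pi\sqrt\tau\le\sqrt{1+\kappa}\,\big(\sqrt{F(0)}+\sqrt{F(T)}\big)+o(1).$$

*Proof.* **Step 1: filtering the signal.** Fix a small $\nu>0$. Choose a Schwartz function $K$ such that $\hat K(\omega)=\int K(s)e^{-i\omega s}ds$ is supported in $|\omega-8|\le\nu$ and satisfies $0\le\hat K\le1=\hat K(8)$. Define
$$g(t)=\int K(s)\,(q1_{[0,T]})(t-D^2s)\,ds .$$
Choose $\Lambda$ so that $\int_{|s|>\Lambda}|K'|\le\nu$. By Lemma II.5, if $\delta$ is small depending on $\nu$, then $||q|-1|\le\nu$ and
$$\|g\|_{L^2}^2\le(1+\nu)^2T,\qquad|D^2\dot g-8iq|\le C\nu\quad\text{on }[\Lambda D^2,T-\Lambda D^2].\tag{16}$$
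Also $|g|+D^2|\dot g|\le C_\nu$ at all times.

**Step 2: the test wave.** Let $c=\sqrt2$ be the speed of sound. We have $g(t)=\int\Gamma(k)e^{ickt}dk$, where $\Gamma$ is smooth and supported in $|cD^2k-8|\le\nu$. With the Bessel function $J_2$, put
$$\zeta(t,x)=\operatorname{Re}\Big(e^{-2i\theta}\int\Gamma(k)\,e^{ickt}\,\frac{8}{k^2}J_2(kr)\,dk\Big).$$
This function is Schwartz in $x$ and solves $\zeta_{tt}=2\Delta\zeta$. Plancherel's theorem for the Hankel transform gives
$$\mathcal H:=\int\big(|\nabla\zeta|^2+\tfrac12\zeta_t^2\big)dx=128\pi\int|\Gamma|^2k^{-3}dk,$$
while $\|g\|_{L^2}^2=(2\pi/c)\int|\Gamma|^2dk$. On the support of $\Gamma$ we have $k^3=(1+O(\nu))128\sqrt2\,D^{-6}$. Hence
$$\mathcal H\le\tfrac12(1+C\nu)D^6T.\tag{17}$$

At a fixed $x$, each derivative of $\zeta$ is the real part of a convolution in time of the bounded function $q1_{[0,T]}$ with an explicit kernel. We estimate the $L^1$ norm of that kernel. For $r\le3D^2$ we use the power series
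$$8k^{-2}J_2(kr)e^{-2i\theta}=\bar z^2\big(1-k^2r^2/12+\dots\big).$$
For larger $r$ we write $J_2(s)=\sum_\pm e^{\pm is}m_\pm(s)$, with symbols $m_\pm$ of order $-1/2$. The factors $e^{\pm ikr}$ only translate the kernel in time. We obtain, for derivatives of order $m\le4$,
$$|\partial_{t,x}^m\zeta|\le C_\nu D^{4-2m}(1+r/D^2)^{-1/2},\qquad\big|\nabla^2\big(\zeta-\operatorname{Re}(\bar gz^2)\big)\big|\le C_\nu r^2/D^4\quad(r\le3D^2).\tag{18}$$

Define
$$\xi=\chi(x/D^2)\operatorname{Im}(\bar gz^2),\qquad X=\nabla\zeta+\nabla^\perp\xi .$$
The Cauchy–Riemann equations give $\nabla^\perp\xi=-\nabla\operatorname{Re}(\bar gz^2)$ for $r\le2D^2$. Therefore
$$|\nabla X|\le C_\nu\min\big((r/D^2)^2,\ (r/D^2)^{-1/2}\big).$$
The vanishing of $\nabla X$ at the origin is what removes the cores from the estimates below.

**Step 3: the exchange identity.** Let
$$\mathcal F=\int\big(j\cdot\nabla\zeta-\tfrac12\eta\zeta_t\big)-\int\xi\operatorname{curl}j .$$
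By (7), (8) and the equation for $\zeta$,
$$\dot{\mathcal F}=-\int\xi_t\operatorname{curl}j+\int\mathbb T:\nabla X-\frac12\int\eta\,\Delta^2\zeta.\tag{19}$$

The first term is the golden rule coefficient. By (10),
$$\int\chi(x/D^2)z^2\operatorname{curl}j=\pi D^2q+O(\sqrt\delta\,D^2).$$
By (16), on $[\Lambda D^2,T-\Lambda D^2]$ the first term therefore equals
$$-\pi D^2\operatorname{Im}(\dot{\bar g}q)+O(C_\nu\sqrt\delta)=8\pi+O(\nu+C_\nu\sqrt\delta).$$
It is bounded on the rest of $[0,T]$.

In the second term, the disc $r\le D$ contributes $O(C_\nu D^{-2}\log D)$, by (11). For $r>D$, put $v=\bar u_a\psi$ and $A=2\nabla\theta$. Since $|A_a-A|\le CD^2r^{-3}$, we have
$$|\mathbb T-2A\otimes A|\le C\big(e(v)+r^{-1}e(v)^{1/2}+D^2r^{-4}\big).$$
The function $A\otimes A:\nabla X$ contains only the harmonics $e^{\pm2i\theta}$, so its integral over each circle vanishes. Moreover $\|r^{-1}\nabla X\|_2\le C_\nu$. By (3), the second term is $O(C_\nu\sqrt\delta)+o(1)$.

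In the third term, the disc $r\le D$ contributes $o(1)$, by (11) and (18). Its complement contributes at most $C\sqrt\delta\,D^{-6}\mathcal H^{1/2}\le C\sqrt\delta$, by (17).

Taking $\delta$ smaller if necessary, we conclude that
$$\mathcal F(T)-\mathcal F(0)\ge(8\pi-C\nu-o(1))\,T .$$

**Step 4: the end points.** Let $|b_i|\le3D/4$ and $v=\bar u_b\psi$. Since $\operatorname{div}A_b=0$, we may replace $j$ by $j-A_b$ in the term $\int j\cdot\nabla\zeta$. For $r>D$,
$$|j-A_b|\le|\nabla v|+|\eta||\nabla v|+|\eta||A_b| .$$
By (17) and (18), the last two summands contribute $O(D^5)$ to $\mathcal F$. The disc $r\le D$ and the term containing $\xi$ contribute $O(C_\nu D^3\log D)$. The Cauchy–Schwarz inequality then gives
$$|\mathcal F(t)|\le\sqrt{2F(t)\mathcal H}+o(D^6)\le(1+C\nu)\sqrt{\tau F(t)}\,D^6+o(D^6).$$
We insert this into the result of Step 3, divide by $\sqrt\tau D^6$, and choose $\nu$ small in terms of $\kappa$. $\square$

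## IV. Majorants

We now show that the pair cannot expand much faster. It can only do so by sending angular momentum through a circle of radius slightly below $D^2$, so we need an integrated bound for the energy there.

Fix $\kappa\in(0,1)$ and set
$$\sigma=\kappa/15,\qquad\epsilon=\sigma/10,\qquad\ell_0=D^{2-2\sigma},\qquad R=D^{2-\sigma},\qquad\ell_1=D^7 .$$
Constants may now depend on $\kappa$. Throughout the section we assume that
$$\psi(t)\text{ is a }(D,\delta)\text{-pair for }0\le t\le T\le D^{6-\kappa},\qquad|P(0)|\le\log D.\tag{20}$$

Let $v=e^{-2i\theta}\psi$ and $A=2\nabla\theta$. By (3), the energy of $v$ in $\{r>D\}$ is at most $C$, and it is at most $3\delta$ on each disc of radius $2$ in that region. So Lemma II.1 applies for $r\ge2D$. The phase $\varphi$ is single valued because $\nabla\varphi\in L^2$, and we take it continuous in time. Thus
$$j=A+\nabla\Theta+p+\eta A,\qquad r\ge2D.\tag{21}$$

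### A. Low frequencies

Let $\Theta_D$ be the mean of $\Theta$ on $\{2D<r<3D\}$. On the whole plane define
$$\Theta^\sharp=(1-\chi(x/D))(\Theta-\Theta_D),\qquad A^\sharp=(1-\chi(x/D))A,\qquad p^\sharp=j-A^\sharp-\nabla\Theta^\sharp .$$
Then $\operatorname{div}A^\sharp=0$, $\|\nabla\Theta^\sharp\|_2\le C$, and $\|\eta\|_2^2\le C\log D$. We denote by $\Pi_{\le\mu}$ and $\Pi_\nu$ smooth radial Littlewood–Paley projections.

**Lemma IV.1.** *For $D^{-8}\le\mu\le D^{-2+3\sigma}$ and $|x|\le D^8$,*
$$\int_0^T\big(|\Pi_{\le\mu}\eta|^2+|\Pi_{\le\mu}\nabla\Theta^\sharp|^2\big)(t,x)\,dt\le C\mu\log^4D .$$

*Proof.* Frequencies below $D^{-8}$ are handled by Bernstein's inequality. It therefore suffices to prove the bound $C\nu\log^4D$ for each dyadic piece $\Pi_\nu$, with $D^{-8}\le\nu\le\mu$. Our choice of $\sigma$ ensures that
$$T\nu^3(1+D^2\nu)^2\le C.\tag{22}$$
If $\mathbb Q$ is the projection onto gradients, then $\Pi_\nu\nabla\Theta^\sharp=\Pi_\nu\mathbb Qj-\Pi_\nu\mathbb Qp^\sharp$.

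*The term containing $p^\sharp$.* By (21), the $L^1$ norm of $p^\sharp$ is $O(1)$ on each dyadic annulus outside $\{r<3D\}$. By (11), it is $O(D\log D)$ on $\{r<4D\}$. By (10), replacing $\chi(x/D)$ with $\chi(x/2D)$ changes $P$ by $O(1)$. In the modified integral only $p^\sharp$ contributes, because $\operatorname{curl}A^\sharp$ is radial. An integration by parts and Lemma II.4 give
$$\Big|\int_{r<4D}p^\sharp\Big|\le|P(t)|+C\le C\log D .$$
The kernel of $\Pi_\nu\mathbb Q$ is $\nu^2$ times a Schwartz function of $\nu x$. Expanding it to first order on $\{r<4D\}$, we get
$$|\Pi_\nu\mathbb Qp^\sharp(t,x)|\le C\nu^2(1+D^2\nu)\log D .$$
By (22), this is enough.

*The acoustic terms.* Let $\omega$ be the Fourier multiplier $\sqrt{2|k|^2+|k|^4}$, and put $Y=\Pi_\nu(\eta+2i\omega^{-1}\operatorname{div}j)$. By (7),
$$Y_t=i\omega Y-2i\omega^{-1}\Pi_\nu\operatorname{div}\operatorname{div}\mathbb T .$$
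Both $\Pi_\nu\eta$ and $\Pi_\nu\mathbb Qj$ are obtained from $Y$ and $\bar Y$ by multipliers of order zero. Such multipliers do not affect the estimates that follow.

The field $j-A^\sharp$ has norm $O(\log D)$ in $L^2+L^1$, so $\|Y(0)\|_2\le C\log D$. Polar coordinates in $k$ and Plancherel's theorem in $t$ give
$$\int|e^{it\omega}Y(0)(x)|^2dt\le C\nu\log^2D .$$

For the Duhamel term, (22) shows that $e^{it(\omega-c|k|)}$ is a symbol of order zero on $|k|\sim\nu$, uniformly for $0\le t\le T$. The kernel acting on $\mathbb T$ therefore obeys the usual bound for the wave equation,
$$|\mathcal K(t,y)|\le C\nu^3(1+\nu|y|)^{-1/2}\big(1+\nu\big||y|-ct\big|\big)^{-4}.$$
This follows from stationary phase in the angle and integration by parts in $|k|$. By (11), the region $|y|>D^9$ contributes at most $C\nu^2$ at each time.

Split the remaining region into $O(\log D)$ pieces: the disc $|y|<L$ with $L=1/\nu$, and dyadic annuli $|y|\sim L\ge1/\nu$. On each piece, $\int|\mathbb T(s,x-y)|dy\le C\log D$ by (11). The contribution $B_L(t)$ of a piece consequently satisfies
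$$\|B_L\|_{L^\infty(0,T)}\le C\nu^3(\nu L)^{-1/2}L\log D,\qquad\|B_L\|_{L^1(0,T)}\le C\nu^2(\nu L)^{-1/2}\,T\log D .$$
For the first bound we take the supremum of $|\mathcal K|$ in $y$ before integrating in time. For the second we integrate $|\mathcal K|$ in time first. Multiplying the two bounds gives
$$\|B_L\|_{L^2(0,T)}^2\le C\nu^4T\log^2D\le C\nu\log^2D .$$
Summation over the pieces completes the proof. $\square$

### B. The mean pressure

Let $\ell_0\le\ell\le8\ell_1$. By a *bump* we mean a radial function $h$ supported in $\mathcal C_\ell=\{\ell/2<r<2\ell\}$, with $|\nabla^kh|\le C_k\ell^{-k}$ for all $k$. Put
$$E_\ell(t)=\int_{\ell/4<r<4\ell}e(v),\qquad I_\ell=\int_0^TE_\ell\,dt,\qquad J_\ell=\int_0^T\!\!\int_{\ell/4<r<4\ell}|\nabla v|^2 .$$
The symbol $\mathcal R_\ell$ stands for any quantity bounded in modulus by $C(\sqrt\delta\,I_\ell+D^{2\epsilon}\ell)$. Since $T\le\ell^3$, the time integral of a term of size
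$$O\big(\sqrt\delta\,E_\ell+\ell^{-1}E_\ell^{1/2}\big)$$
is of this form. We call such terms *negligible*. We shall often use that $\int hA\cdot\nabla f=0$ for radial $h$ and single valued $f$.

**Lemma IV.2.** *For every bump $h$,*
$$\Big[\int h\Theta\Big]_0^T+\int_0^T\!\!\int h\big(\eta+\tfrac12\eta^2+|A|^2\big)=\mathcal R_\ell,\tag{23}$$
$$\int_0^T\!\!\int h\eta^2\le C\sqrt{I_\ell J_\ell}+\mathcal R_\ell.\tag{24}$$

*Proof.* **Step 1: the time derivative of the phase.** The function $v$ solves
$$iv_t+\Delta v+2iA\cdot\nabla v-(|A|^2+\eta)v=0 .$$
Convolve with $\phi$ and use $\varphi_t=\operatorname{Im}(\partial_tv_1/v_1)$. Since $\phi*(\eta v)=v_1\,(\phi*\eta)+O(m^2)$, we find, with $m$ the local quantity of Lemma II.1,
$$\varphi_t=-\phi*\eta+\operatorname{div}\operatorname{Re}(\nabla v_1/v_1)+O(m^2+r^{-2}).\tag{25}$$
The Sobolev–Poincaré inequality gives
$$\|\eta-\phi*\eta\|_{L^2(B_1)}\le C\|\nabla\eta\|_{L^1(B_2)}\le C\|\nabla v\|_{L^2(B_2)}.$$
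Hence, on concentric discs,
$$\|\varphi_t+\eta\|_{L^2(B_1)}\le C\big(\|\nabla v\|_{L^2(B_2)}+m^2+r^{-2}\big).\tag{26}$$

Fix a bump $h_0\ge0$ of integral $\ell^2$, and set $\langle\varphi\rangle=\ell^{-2}\int h_0\varphi$ and $\tilde\varphi=\varphi-\langle\varphi\rangle$. By (25),
$$\ell^2\frac d{dt}\langle\varphi\rangle=-\int h_0\eta+O(1).$$

**Step 2: equipartition.** Since $A\cdot\nabla h=0$, the first equation in (7) gives
$$\frac d{dt}\,\frac12\int h\tilde\varphi\eta=\int h\big(\tfrac12\varphi_t\eta+\nabla\varphi\cdot j\big)-\frac12\frac{d\langle\varphi\rangle}{dt}\int h\eta+\int\tilde\varphi\,(\nabla\Theta+p)\cdot\nabla h .$$
By Poincaré's inequality, $|\int h\tilde\varphi\eta|\le C\ell$. By (21) and (9), replacing $j$ with $\nabla\Theta$ in the first integral on the right makes a negligible error.

For the other two integrals we use Lemma IV.1 with $\mu=D^\epsilon/\ell$. Every bump satisfies $\|h-\Pi_{\le\mu}h\|_2\le CD^{-20}$, so
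$$\int_0^T\Big|\int h\eta\Big|^2dt\le CD^{3\epsilon/2}\ell^3 .$$
Together with Step 1, this shows that the time integral of the second term is $\mathcal R_\ell$.

Next, write $\varphi=\Theta-\beta$ and split $\Theta^\sharp$ at frequency $\mu$. Poincaré's inequality and the rapid decay of the kernel of $\Pi_{\le\mu}$ give
$$\ell^{-1}\|\tilde\varphi\|_{L^2(\mathcal C_\ell)}\le CD^{-\epsilon}E_\ell^{1/2}+C\|\Pi_{\le\mu}\nabla\Theta^\sharp\|_{L^2(\mathcal C_\ell)}+CD^{-20}.$$
By Lemma IV.1, the square of the middle term has time integral at most $CD^{3\epsilon/2}\ell$. Thus the time integral of $\int\tilde\varphi\,\nabla\Theta\cdot\nabla h$ is $\mathcal R_\ell$.

Finally, $\nabla\varphi$ is bounded in $L^4$, so Morrey's inequality gives $|\tilde\varphi|\le C\ell^{1/2}$ on $\mathcal C_\ell$. The term $\int\tilde\varphi\,p\cdot\nabla h$ is therefore negligible. We have proved that
$$\int_0^T\!\!\int h\big(\tfrac12\varphi_t\eta+\nabla\varphi\cdot\nabla\Theta\big)=\mathcal R_\ell.\tag{27}$$
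Writing $\eta^2=(\varphi_t+\eta)\eta-\varphi_t\eta$ and using (26), (27) and (9), we obtain (24).

**Step 3: Bernoulli's law.** Insert $\psi=e^{i(2\theta+\varphi)}(1+\alpha+i\beta)$ into (1), remove the exponential factor, and take the real part. With $B=A+\nabla\varphi$, the result is
$$\Theta_t+\eta+|B|^2+B\cdot\nabla\beta+(\varphi_t+\eta)\alpha=\Delta\alpha-\operatorname{div}(B\beta)-|B|^2\alpha .$$
Integrate against $h$. By (9), the right side gives a negligible term. On the left, the products $A\cdot\nabla\varphi$ and $A\cdot\nabla\beta$ drop out. Moreover $\alpha=\frac12\eta-\frac12|w|^2$, and $\int h(\varphi_t+\eta)|w|^2$ is negligible by (26) and (9). Hence
$$\frac d{dt}\int h\Theta+\int h\big(\eta+\tfrac12\eta^2+|A|^2\big)+\int h\big(\tfrac12\varphi_t\eta+\nabla\varphi\cdot\nabla\Theta\big)$$
is negligible. Integrating in time and subtracting (27) gives (23). $\square$

### C. Uniform bounds for the majorants

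Let $N=6/\sigma$ and $f(r)=(r/R)^N(1+r/R)^{\epsilon-N}$. Then
$$\epsilon\le rf'/f\le N,\qquad f(\ell_1)\le D^{7\epsilon},\qquad f(\ell_i)/\ell_i\le D^{-6}\quad(i=0,1).$$
We define the majorants
$$\mathcal I=\int_0^T\!\!\int_{3\ell_0<r<2\ell_1}\frac fr\,e(v),\qquad\mathcal J=\int_0^T\!\!\int_{3\ell_0<r<2\ell_1}\frac fr\,|\nabla v|^2 .$$

**Lemma IV.3.** *If $\delta$ is small enough, depending on $\kappa$, then $\mathcal I\le CD^{9\epsilon}$.*

*Proof.* Sums below run over dyadic $\ell\in[\ell_0,8\ell_1]$. The regions $r\sim\ell_0$ and $r\sim\ell_1$ contribute $O(1)$ to any space-time integral of $(f/r)e(v)$, because $T\le D^6$. Therefore
$$\sum_\ell\frac{f(\ell)}\ell\,|\mathcal R_\ell|\le C\sqrt\delta\,\mathcal I+CD^{9\epsilon}.$$
Summing (24) with these weights and applying the Cauchy–Schwarz inequality, we get, for small $\delta$,
$$\mathcal I\le C\mathcal J+CD^{9\epsilon}.\tag{28}$$

Put $\tilde f=f\,(1-\chi(x/\ell_0))\,\chi(x/\ell_1)$ and $X=\tilde f\,x/r$. We use the identities
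$$r^{-2}|\partial_\theta\psi|^2=r^{-2}|\partial_\theta v|^2+2A\cdot(\nabla\Theta+p)+(1+\eta)|A|^2,\qquad2\int\frac{\tilde f}r|A|^2=\int|A|^2\operatorname{div}X .$$
The second equation in (7) then gives
$$\begin{aligned}\frac d{dt}\int X\cdot j={}&2\int\Big(\tilde f'|\partial_rv|^2+\frac{\tilde f}{r^3}|\partial_\theta v|^2\Big)+\int\big(\eta+\tfrac12\eta^2+|A|^2\big)\operatorname{div}X\\&+\int\Big(\frac{\tilde f}r\big(4A\cdot p+2\eta|A|^2\big)-\tfrac12\eta\,\Delta\operatorname{div}X\Big).\end{aligned}$$
A dyadic partition of unity writes $\operatorname{div}X$ as a sum of bumps with coefficients $f(\ell)/\ell$. The last line is a sum of negligible terms with the same coefficients. By (23), the time integral of the second integral on the right equals
$$\Big[\int X\cdot\nabla\Theta\Big]_0^T+\sum_\ell\frac{f(\ell)}\ell\,\mathcal R_\ell .$$
By (21), $\int X\cdot(j-\nabla\Theta)=\int X\cdot p=O(D^{7\epsilon})$. We conclude that
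$$2\epsilon\,\mathcal J\le C\sqrt\delta\,\mathcal I+CD^{9\epsilon}.$$
For small $\delta$, this and (28) prove the lemma. $\square$

### D. Equation for the moment of inertia

Let $\mathcal M(t)=\int\chi(x/D)\,r^2\operatorname{curl}j$.

**Proposition IV.4.** *Assume (20), with $\delta$ small enough depending on $\kappa$. Then $|\mathcal M(T)-\mathcal M(0)|\le CD^{2-\epsilon}$.*

*Proof.* Let $h=\chi(x/R)r^2$. By (10), $\int h\operatorname{curl}j=\mathcal M+O(R)$. In polar components,
$$\mathbb T:\nabla\nabla^\perp h=r\,(h'/r)'\,\mathbb T_{r\theta},\qquad\mathbb T_{r\theta}=\frac2r\operatorname{Re}(\partial_r\bar v\,\partial_\theta v)+\frac4r\,j_r .$$
The factor $r(h'/r)'$ is bounded and supported in $2R\le r\le3R$. By (8) and the first equation in (7),
$$\Big|\frac d{dt}\Big(\int h\operatorname{curl}j+2\int\frac{h'}r\,\eta\Big)\Big|\le C\int_{2R<r<3R}|\nabla v|^2 .$$
By Lemma IV.3, the time integral of the right side is at most $CRD^{9\epsilon}=CD^{2-\epsilon}$. Finally, $|\int(h'/r)\eta|\le CR\sqrt{\log D}$. $\square$

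## V. Large time behavior of the solution

*Proof of the Theorem.* Choose $\delta\le\kappa$ so small that Proposition III.1 holds with $\delta$ and $\kappa/2$, and Proposition IV.4 holds with $3\delta$. Then choose $\lambda_0\le1$ according to Proposition II.6.

**Step 1: the upper bound.** Let $\tau=(1+\kappa)\lambda/(32\pi)$, and suppose that $T_n>\tau D_n^6$ along a subsequence. By Proposition II.6, $\psi_n$ is a $(D_n,\delta)$-pair on $[0,\tau D_n^6]$, and $\limsup F(\tau D_n^6)\le2\pi\lambda$. Also $F(0)\le\delta_n\to0$. Proposition III.1 gives
$$(1+\kappa)\,2\pi\lambda=64\pi^2\tau\le(1+\kappa/2)\,2\pi\lambda,$$
a contradiction. Hence $T_n\le\tau D_n^6<D_n^6$ for large $n$. The assertions following (5) now come from Proposition II.6 and (14), applied along arbitrary sequences of times.

**Step 2: the lower bound.** Suppose that $T_n<D_n^{6-\kappa}$ along a subsequence. Let $x_n=P_n(0)/4\pi$, which is $o(D_n)$, and put $\tilde\psi_n=\psi_n(\cdot+x_n)$. For large $n$, these solutions are $(D_n,3\delta)$-pairs on $[0,T_n]$. By (10), their centres satisfy
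$$\tilde P_n(0)=P_n(0)-4\pi x_n+O(1)=O(1).$$
So (20) holds for $\tilde\psi_n$, and Proposition IV.4 gives
$$\tilde{\mathcal M}_n(T_n)-\tilde{\mathcal M}_n(0)=o(D_n^2).$$
On the other hand, a translation by $o(D_n)$ does not change the limits in (14). Thus $\tilde{\mathcal M}_n(t)=\pi d_n(t)^2+o(D_n^2)$, and the same difference equals
$$\pi\big((1+\lambda)^2-1\big)D_n^2+o(D_n^2).$$
This contradiction completes the proof. $\square$

*Proof of the Corollary.* Otherwise there are solutions $\psi_n$ which are $(D_n,\delta_n)$-pairs on all of $[0,D_n^6]$, with $D_n\to\infty$ and $\delta_n\to0$. By Lemma II.3, $d_n(t)/D_n\to1$ uniformly on these intervals. The Theorem, however, gives $d_n(T_n)=(1+\lambda)D_n$ at a time $T_n<D_n^6$.

The last assertion follows because (3) is invariant under rotations about the origin and under constant changes of phase. $\square$

## VI. Appendices

We collect here the published results used above.

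### A. The Cauchy problem

Let $V\in L^\infty(\mathbb R^2)$ be such that $\nabla|V|$, $1-|V|^2$ and all $\nabla^kV$ with $k\ge2$ belong to $L^2$. Bethuel and Smets [5] prove that each datum in $V+H^1$ gives a unique global solution $\psi=V+u$ of (1), with $u\in C(\mathbb R,H^1)$. They also prove conservation of
$$\int\Big(\tfrac12|\nabla u|^2-\operatorname{Re}(\bar u\,\Delta V)+\tfrac14\eta^2\Big).$$

For $\psi(0)\in\mathcal X$, Lemma II.1 applies to $e^{-2i\theta}\psi(0)$ outside a large disc $\{r<L\}$. The phase $\varphi$ is single valued there, and all its derivatives of positive order are in $L^2$. Hence $V=(1-\chi(x/L))e^{i(2\theta+\varphi)}$ is admissible, and $\psi(0)\in V+H^1\subset\mathcal X$. Since $\nabla\theta\cdot\nabla\varphi$ has mean zero on circles, the limit defining $\mathcal E$ exists. An integration by parts shows that $\mathcal E$ differs from the conserved quantity above by a constant.

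### B. Concentration of the vorticity

The core energy of Bethuel, Brezis and Hélein [3] is
$$\gamma=\lim_{R\to\infty}\Big(\min\Big\{\int_{r<R}e(u):u=e^{i\theta}\text{ on }r=R\Big\}-\pi\log R\Big).$$
Part (a) below is due to Jerrard and Soner [10]. Part (b) is the lower bound of Alicandro and Ponsiglione [2], for one vortex at the centre of a disc. Both are written in our scaling, with $\operatorname{curl}j=2\det\nabla\psi$.

**Theorem VI.1.** *Let $B$ be a disc, let $D_n\to\infty$, and let $\psi_n\in H^1(D_nB)$ satisfy $E_n:=\int_{D_nB}e(\psi_n)\le C\log D_n$. Consider the functionals $h\mapsto\int h(x/D_n)\operatorname{curl}j(\psi_n)$, in the norm dual to the Lipschitz functions with compact support in $B$.*

*(a) A subsequence converges to a finite sum $2\pi\sum k_i\delta_{x_i}$, with $k_i\in\mathbb Z$ and $\pi\sum|k_i|\le\liminf E_n/\log D_n$.*

*(b) If $B=B_\rho(x_0)$ and the functionals converge to $2\pi\delta_{x_0}$, then $\liminf\big(E_n-\pi\log(\rho D_n)\big)\ge\gamma$.*

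## References

[1] R. Adami, D. Noja, C. Ortoleva, *Asymptotic stability for standing waves of a NLS equation with concentrated nonlinearity in dimension three. II*, arXiv:1507.04626.

[2] R. Alicandro, M. Ponsiglione, *Ginzburg–Landau functionals and renormalized energy: a revised Γ-convergence approach*, J. Funct. Anal. 266 (2014).

[3] F. Bethuel, H. Brezis, F. Hélein, *Ginzburg–Landau Vortices*, Birkhäuser, 1994.

[4] F. Bethuel, R. L. Jerrard, D. Smets, *On the NLS dynamics for infinite energy vortex configurations on the plane*, Rev. Mat. Iberoam. 24 (2008).

[5] F. Bethuel, D. Smets, *A remark on the Cauchy problem for the 2D Gross–Pitaevskii equation with nonzero degree at infinity*, Differential Integral Equations 20 (2007).

[6] J. E. Colliander, R. L. Jerrard, *Vortex dynamics for the Ginzburg–Landau–Schrödinger equation*, Int. Math. Res. Not. (1998).

[7] M. del Pino, R. Juneman, M. Musso, *Vortex dynamics for the Gross–Pitaevskii equation*, arXiv:2507.18590.

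[8] P. Gérard, *The Gross–Pitaevskii equation in the energy space*, Contemp. Math. 473 (2008).

[9] P. Gravejat, E. Pacherie, D. Smets, *On the stability of the Ginzburg–Landau vortex*, arXiv:2106.02511.

[10] R. L. Jerrard, H. M. Soner, *The Jacobian and the Ginzburg–Landau energy*, Calc. Var. Partial Differential Equations 14 (2002).

[11] R. L. Jerrard, D. Spirn, *Refined Jacobian estimates and Gross–Pitaevsky vortex dynamics*, Arch. Ration. Mech. Anal. 190 (2008).

[12] V. I. Klyatskin, *Sound radiation by a system of vortices*, Fluid Dynamics 1 (1966).

[13] M. J. Lighthill, *On sound generated aerodynamically. I. General theory*, Proc. Roy. Soc. London A 211 (1952).

[14] F.-H. Lin, J. X. Xin, *On the incompressible fluid limit and the vortex motion law of the nonlinear Schrödinger equation*, Comm. Math. Phys. 200 (1999).

[15] W. Möhring, *On vortex sound at low Mach number*, J. Fluid Mech. 85 (1978).

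[16] C. S. Morawetz, *Time decay for the nonlinear Klein–Gordon equation*, Proc. Roy. Soc. London A 306 (1968).

[17] J. C. Neu, *Vortices in complex scalar fields*, Physica D 43 (1990).

[18] Yu. N. Ovchinnikov, I. M. Sigal, *Long-time behaviour of Ginzburg–Landau vortices*, Nonlinearity 11 (1998).

[19] A. Soffer, M. I. Weinstein, *Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations*, Invent. Math. 136 (1999).

[20] R. Venkatraman, *Periodic orbits of Gross–Pitaevskii in the disc with vortices following point vortex flow*, Calc. Var. Partial Differential Equations 56 (2017).
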